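\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=3cm,right=3cm,bottom=2cm,top=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sA}{\mathsf{A}}
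\newcommand{\sS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Averaging and Homogenization for Fractional Langevin Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the law of the overdamped fractional Langevin equation depends continuously on its Gibbs measure in the weak topology, with no control on the derivatives of the potential. The Markovian analogue is false. The result gives a canonical solution for potentials of the scaling-critical regularity $L^\infty$. We obtain an averaging principle, in H\"older norm in probability, for fully coupled slow-fast systems with arbitrary bounded microstructure and without contractivity. The key estimate is a gain of differentiability for the resolvent of a Markovian lift. We also show that a periodic potential does not change the subdiffusive scaling limit of the inertial generalized Langevin equation with power-law memory, as predicted by Goychuk and H\"anggi.
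\end{abstract}

{\hypersetup{hidelinks}\tableofcontents}

\section{Introduction and Main Results}

This article concerns slow-fast systems in which both the noise and the friction are fractional:
\begin{align}
X_t^\eps&=X_0-I^\alpha\big[\nabla_xV^\eps(X^\eps,Y^\eps)\big](t)+\sigma_\alpha B_t,\label{eq:slow}\\
Y_t^\eps&=Y_0-\eps^{-\beta}I^\beta\big[\nabla_yV^\eps(X^\eps,Y^\eps)\big](t)+\eps^{-\frac\beta2}\sigma_\beta\hat B_t.\label{eq:fast}
\end{align}
Here $\alpha,\beta\in(0,1)$, $\sigma_\alpha^2=2/\Gamma(1+\alpha)$, and $I^\alpha[f](t)=\Gamma(\alpha)^{-1}\int_0^t(t-s)^{\alpha-1}f(s)\,ds$. The processes $B$ and $\hat B$ are fractional Brownian motions (fBm) in $\R^d$ and $\R^n$ with Hurst parameters $\frac\alpha2$ and $\frac\beta2$. They are independent of each other and of $(X_0,Y_0)$. We allow $n=0$, in which case $\eps$ enters only through the potential.

Each line is an instance of the overdamped \emph{fractional Langevin equation}
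\begin{equation}\label{eq:fle}
X_t=X_0-I^\alpha\big[\nabla V(X)\big](t)+\sigma_\alpha B_t.
\end{equation}
This is the integrated form of
\begin{equation}\label{eq:friction}
\int_0^tk_\alpha(t-s)\,dX_s=-\nabla V(X_t)+\xi^\alpha_t,\qquad k_\alpha(t)=\frac{t^{-\alpha}}{\Gamma(1-\alpha)},
\end{equation}
where $\xi^\alpha$ is fractional Gaussian noise with covariance $k_\alpha(|t-s|)$, that is, of Hurst parameter $1-\frac\alpha2$. Kubo's fluctuation-dissipation relation \cite{Kub66} requires the same kernel in the friction and in the noise. Equation \eqref{eq:fle} is therefore the form which fractional dynamics takes in thermal equilibrium, and it is a standard model for proteins and viscoelastic media \cite{KX04,Goy09,LLL17}.

Fractional averaging has been developed for ordinary friction, that is, with $I^1$ in place of $I^\alpha$. Hairer and Li \cite{HL20} showed that a slow motion driven by an fBm with $H>\frac12$ converges in probability to the solution of the equation with averaged coefficients, provided the fast motion is Markovian. Li and Sieber \cite{LS22} allowed a fast motion driven by fBm whose drift is contractive up to a small defect. They also named the generalized Langevin equation with a memory kernel as a field of application. In these works and in the surrounding theory, see e.g.\ \cite{Hai05,LPS23,BG26,YX26}, all memory resides in the noise, and the state evolves by a flow once the noise is given. In \eqref{eq:friction} the past of the solution acts on the present through a non-integrable kernel. There is no flow, and the correlations of the fast motion are not integrable even for a quadratic potential. For generalized Langevin equations, homogenization is known when the kernel is a finite sum of exponentials \cite{OP11,PSV21}. The rigorous long-time results on power-law kernels that we know of concern the linear equation \cite{MN18} or equilibrium in a confining well \cite{LLL17,GHMN20}.

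The Markovian case $\alpha=1$ suggests that the effective dynamics should be complicated. In one dimension, a periodic perturbation $U(x/\eps)$ of the potential multiplies the mobility by $(\int_0^1e^U\int_0^1e^{-U})^{-1}$ \cite{LJ62}. In higher dimensions the factor is a matrix which depends on the geometry of $U$ through a cell problem \cite{DDP23}. Our main result shows that for $\alpha<1$ none of this happens: the limit depends on the microstructure only through the weak limit of the Gibbs measures.

We write $\gamma$ for the standard Gaussian measure in any dimension.

\begin{definition}
For $M>0$, let $\I_M$ be the set of probability measures $\nu\leq e^M\gamma$, and let $\G_M$ be the set of $\pi\in\I_M$ with $\pi\geq e^{-M}\gamma$. Both sets carry the topology of weak convergence. We call $\pi\in\G_M$ \emph{smooth} if $\log(d\pi/d\gamma)\in\C_b^2$.
\end{definition}

A measure $\pi\in\G_M$ is thus of the form $e^{-V}dx$, where $V$ differs from $\frac12|x|^2$ by a bounded measurable function. Throughout, $T>0$ and $\eta\in(0,\frac\alpha2)$ are arbitrary, and $\C^\eta$ is the closure of the smooth paths on $[0,T]$ in the $\eta$-H\"older norm.

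\begin{theorem}[Continuity in the Gibbs Measure]\label{thm:continuity}
Let $\alpha\in(0,1)$ and $M>0$. There is a unique continuous map $(\pi,\nu)\mapsto\prob_{\pi,\nu}$ from $\G_M\times\I_M$ to the probability measures on $\C^\eta$ with the following property: if $\pi=e^{-V}dx$ is smooth, then $\prob_{\pi,\nu}$ is the law of the solution to \eqref{eq:fle} with $X_0\sim\nu$.

The law $\prob_{\pi,\pi}$ is stationary and reversible with one-time marginal $\pi$. In particular, for $\pi_j\in\G_M$, the laws $\prob_{\pi_j,\pi_j}$ converge if and only if the measures $\pi_j$ converge weakly.
\end{theorem}

By the formula for the mobility above, the theorem is false for $\alpha=1$. It is also a statement on regularization by noise, since it assigns a solution to the distributional drift $-\nabla V$ which does not depend on how $V$ is approximated. If $X$ solves \eqref{eq:fle}, then $\ell^{-1}X_{\ell^{2/\alpha}t}$ solves the same equation with potential $V(\ell\,\cdot)$, so the regularity $V\in L^\infty$ is scaling critical. The pathwise and sewing methods for singular fractional equations \cite{CG16,GG25,DHL26} work in subcritical regimes. A related use of reversibility for a singular drift appears in \cite{BZ14}.

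\begin{theorem}[Averaging Principle]\label{thm:averaging}
Consider \eqref{eq:slow}--\eqref{eq:fast}, where each $V^\eps$ is $\C^2$ with bounded Hessian and $(X_0,Y_0)$ has a Lebesgue density. Suppose that
\begin{equation}\label{eq:bounded}
\sup_{\eps\in(0,1]}\ \sup_{|x|\leq R,\,y\in\R^n}\Big|V^\eps(x,y)-\tfrac12|y|^2\Big|<\infty\qquad\forall\,R>0,
\end{equation}
and that $\int e^{-V^\eps(\cdot,y)}\,dy\to e^{-F}$ in the sense of distributions as $\eps\to0$.
\begin{itemize}
\item If $F$ is $\C^2$ with bounded Hessian, then $X^\eps\to\bar X$ in $\C^\eta$ in probability, where
\[
\bar X_t=X_0-I^\alpha\big[\nabla F(\bar X)\big](t)+\sigma_\alpha B_t.
\]
\item Without any regularity of $F$, suppose that the measures $e^{-V^\eps}dx\,dy$ lie in $\G_M$ and that the law of $(X_0,Y_0)$ lies in $\I_M$. Then $X^\eps$ converges in law to $\prob_{\pi,\nu}$, where $\pi=e^{-F}dx$ and $\nu$ is the law of $X_0$.
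\end{itemize}
\end{theorem}

The bound on the Hessian of $V^\eps$ only serves to define the solution and need not be uniform in $\eps$. We assume no periodicity, no ergodicity, and no separation between the scales of the potential and the time scale $\eps$. The fast potential may have wells of any fixed depth.

\begin{example}
Let $V^\eps(x,y)=F_0(x)+\frac12|y|^2+W(x,x/\eps,\dots,x/\eps^L,y)$, where $F_0\in\C^2$ has bounded Hessian and $W\in\C^2_b$ is $1$-periodic in its $L$ middle arguments. The first part of Theorem~\ref{thm:averaging} applies with
\[
F(x)=F_0(x)-\log\int_{\R^n}\int_{[0,1]^{Ld}}e^{-\frac12|y|^2-W(x,\vartheta,y)}\,d\vartheta\,dy.
\]
For an example with a singular drift, take $V(x)=\frac12|x|^2+h\mathbf 1_{\{x_1>0\}}$ with $h\in\R$. The drift then contains a Dirac mass on a hyperplane, and Theorem~\ref{thm:continuity} defines the solution for all $\alpha\in(0,1)$ and all $h$.
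\end{example}

Goychuk \cite{Goy09} and Goychuk and H\"anggi \cite{GH11} concluded from simulations and physical arguments that viscoelastic subdiffusion is asymptotically insensitive to a periodic potential; see also \cite{CL92} for the quantum problem. We confirm this, first for overdamped motion in a random medium under a weak tilt.

\begin{corollary}\label{cor:random}
Let $V$ be a stationary ergodic $\C^2$ random field on $\R^d$, independent of $B$, such that $V$ and $\nabla^2V$ are bounded. Let $f\in\R^d$ and let $X^\eps$ solve \eqref{eq:fle} with potential $V(x)-\eps f\cdot x$ and $X_0=0$. Then
\[
\Big(\eps X^\eps_{\eps^{-2/\alpha}t}-\sigma_\alpha\eps B_{\eps^{-2/\alpha}t}-\frac{t^\alpha}{\Gamma(1+\alpha)}f\Big)_{t\in[0,T]}\to0\qquad\text{in $\C^\eta$ in probability.}
\]
\end{corollary}

For periodic potentials we can include inertia and general kernels. Consider the generalized Langevin equation
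\begin{equation}\label{eq:gle}
\dot X_t=P_t,\qquad\dot P_t=-\nabla V(X_t)-\int_0^tK(t-s)P_s\,ds+\xi_t,
\end{equation}
where $\xi$ is centered Gaussian with covariance $K(|t-s|)\,\mathrm{id}$ and is independent of $(X_0,P_0)$.

\begin{theorem}[Universality of Subdiffusion]\label{thm:inertial}
Let $K(t)=\int e^{-\lambda t}\,\mathfrak m(d\lambda)$ for a finite positive measure $\mathfrak m$ on $(0,\infty)$, and suppose that $K(t)\sim k_\alpha(t)$ as $t\to\infty$. Let $V$ be smooth and $\mathbb Z^d$-periodic. Assume that $(X_0,P_0)$ has a bounded density with respect to $e^{-V(x)-|p|^2/2}dx\,dp$ on $[0,1)^d\times\R^d$. Then, as $\tau\to\infty$,
\[
\tau^{-\frac\alpha2}(X_{\tau\cdot}-X_0)\to\sigma_\alpha B\quad\text{in law in }\C^\eta,\qquad\E|X_\tau-X_0|^2\sim d\,\sigma_\alpha^2\,\tau^\alpha.
\]
\end{theorem}

For $V=0$ the growth of the mean-square displacement was established by McKinley and Nguyen \cite{MN18}. The point here is that neither the exponent nor the constant depends on $V$.

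The proofs represent $X$ as a sum of Ornstein--Uhlenbeck modes. This device is well known \cite{CC98,Kup04,Goy09}, as are the variance bounds of Kipnis and Varadhan \cite{KV86} and the forward-backward martingales of Lyons and Zheng \cite{LZ88}. What we believe to be new is the following mechanism. For $\alpha<1$ the total mobility of the modes is infinite. A derivative of the potential can therefore be exchanged for a derivative along very fast modes at a very small cost. This makes the Dirichlet form almost diagonal in a Littlewood--Paley decomposition. A hole-filling argument in the manner of Widman \cite{Wid71} then shows that the resolvent gains \emph{more} than one derivative, although the coefficients are merely bounded. This excludes the oscillating correctors of classical homogenization.

\begin{remark}[Scope]
Our results complement those of \cite{LS22} and do not contain them. We use the gradient structure and the fluctuation-dissipation relation, and we do not treat multiplicative noise or the question on ergodic rates raised there. For rough $V$ the law $\prob_{\pi,\nu}$ is characterized as a limit, and we make no claim of pathwise uniqueness. The prediction in \cite{GH11} also covers tilts of fixed size, which remain open.
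\end{remark}

\paragraph{Outline of the article.} Section~\ref{sec:prelim} introduces the Markovian lifts and proves a priori bounds. Section~\ref{sec:resolvent} contains the resolvent estimates and the proof of Theorem~\ref{thm:continuity}. Theorem~\ref{thm:averaging} and Corollary~\ref{cor:random} are proven in Section~\ref{sec:averaging}, and Theorem~\ref{thm:inertial} in Section~\ref{sec:inertial}.

\section{Preliminaries}\label{sec:prelim}

Put $D=d+n$ and $z=(x,y)$, and let $\U_M$ be the set of $U\in\C_b^2(\R^D)$ with $|U|\leq M$. Until Section~\ref{sec:proof_averaging}, the potential in \eqref{eq:slow}--\eqref{eq:fast} is
\[
\tfrac12|z|^2+U(z),\qquad U\in\U_M,
\]
and we set $\rho=e^{-U}$. The constants in $\lesssim$ and $\asymp$ may depend on $\alpha,\beta,D,M,T,\eta$, on moment exponents, and on fixed test functions and parameters. They never depend on $\eps$, on the derivatives of $U$, or on the quantities $N,\Lambda,\Lambda'$ introduced below.

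\subsection{Volterra Equations}

We use two classical facts. If $b$ is Lipschitz and $h$ is continuous, the equation $Z=h-I^\alpha[b(Z)]$ has a unique continuous solution, and the same is true for systems. By the fractional Gr\"onwall inequality and the boundedness of $I^\alpha:L^\infty\to\C^\eta$, two solutions satisfy
\begin{equation}\label{eq:gronwall}
|Z-Z'|_{\C^\eta}\leq C_b\,|h-h'|_{\C^\eta}.
\end{equation}
Second, the Hardy--Littlewood estimate \cite[Lemma 13.1]{SKM93} gives, for $\Theta\in\C^1$ with $\Theta_0=0$,
\begin{equation}\label{eq:hl}
\big|I^\alpha[\dot\Theta]\big|_{\C^\eta}\lesssim|\Theta|_{\C^{\eta+1-\alpha}}.
\end{equation}

The solution of $C=1-I^\alpha[C]$ is a Mittag-Leffler function. It has Laplace transform $p^{\alpha-1}/(1+p^\alpha)$ and the representation \cite{GKMR14}
\begin{equation}\label{eq:kappa}
C(t)=\int_0^\infty e^{-\lambda t}\,\kappa^{(\alpha)}(d\lambda),\qquad\kappa^{(\alpha)}(d\lambda)=\frac{\sin\pi\alpha}{\pi}\,\frac{\lambda^{\alpha-1}\,d\lambda}{1+2\lambda^\alpha\cos\pi\alpha+\lambda^{2\alpha}},
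\end{equation}
where $\kappa^{(\alpha)}$ is a probability measure.

The double Laplace transform of $(s,t)\mapsto\phi(|t-s|)$ is $(\hat\phi(p)+\hat\phi(q))/(p+q)$. Hence the covariance of a coordinate of $\sigma_\alpha B$ has the transform
\[
\frac{p^{-\alpha}q^{-1}+p^{-1}q^{-\alpha}}{p+q}.
\]
Multiplying by $(pq)^{\alpha-1}$ shows that
\begin{equation}\label{eq:noise}
I^{1-\alpha}[\sigma_\alpha B]\overset d=\int_0^\cdot\xi^\alpha_s\,ds.
\end{equation}
Multiplying instead by $p^\alpha q^\alpha(1+p^\alpha)^{-1}(1+q^\alpha)^{-1}$ shows that $(1+I^\alpha)^{-1}\sigma_\alpha B$ has covariance $C(|t-s|)-C(s)C(t)$.

For $i\leq d$ let $\kappa_i=\kappa^{(\alpha)}$, and for $i>d$ let $\kappa_i$ be the image of $\kappa^{(\beta)}$ under $\lambda\mapsto\lambda/\eps$. Let $C_i$ be the Laplace transform of $\kappa_i$. Inverting the linear part, we can rewrite \eqref{eq:slow}--\eqref{eq:fast} for $Z=(X^\eps,Y^\eps)$ as
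\begin{equation}\label{eq:mild}
Z_i(t)=C_i(t)Z_i(0)+\int_0^t\dot C_i(t-s)\,\partial_iU(Z_s)\,ds+G_i(t).
\end{equation}
The $G_i$ are centered Gaussian processes with covariance $C_i(|t-s|)-C_i(s)C_i(t)$, independent of each other and of $Z(0)$.

\subsection{Markovian Lifts}\label{sec:lift}

For an integer $N\geq1$ let $\lambda_k=2^{k/N}$, $|k|\leq N^2$. Put $\kappa_{ik}=\kappa_i((\lambda_{k-1},\lambda_k])$, where the first interval is extended down to $0$ and the last one up to $\infty$. The \emph{lift} is the finite-dimensional diffusion
\begin{equation}\label{eq:lift}
dw_{ik}=-\lambda_k\big(w_{ik}+\sqrt{\kappa_{ik}}\,\partial_iU(z)\big)\,dt+\sqrt{2\lambda_k}\,dW_{ik},\qquad z_i=\sum_k\sqrt{\kappa_{ik}}\,w_{ik},
\end{equation}
driven by independent Wiener processes. Under $\gamma(dw)$ the vector $z$ is standard Gaussian. The lift is a gradient system and is reversible with respect to $\rho(z)\gamma(dw)$. If $(X_0,Y_0)$ has law $a(z)\gamma(dz)$, we start the lift in $a(z)\gamma(dw)$.

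\begin{lemma}\label{lem:lift}
Fix $\eps$ and $U$. As $N\to\infty$, the process $z$ in \eqref{eq:lift} converges in law to $(X^\eps,Y^\eps)$, locally uniformly in time. In particular, if the initial law is proportional to $\rho\gamma$, then $(X^\eps,Y^\eps)$ is stationary and reversible.
\end{lemma}

\begin{proof}
We have $w_{ik}(0)=\sqrt{\kappa_{ik}}z_i(0)+w_{ik}^\perp$, where $w^\perp$ is Gaussian, independent of $z(0)$, and has a law which does not depend on $a$. By variation of constants, $z$ solves \eqref{eq:mild} with $C_i^N(t)=\sum_k\kappa_{ik}e^{-\lambda_kt}$ and with Gaussian processes $G_i^N$ that are independent of $z(0)$ and do not depend on $U$ or $a$. For $U=0$ and $a=1$, the process $z_i$ is stationary with covariance $C_i^N$. Hence $G_i^N$ has covariance $C_i^N(|t-s|)-C_i^N(s)C_i^N(t)$.

The discrete measures converge weakly to $\kappa_i$, so $C_i^N\to C_i$ locally uniformly and $\dot C_i^N\to\dot C_i$ pointwise on $(0,\infty)$. By Scheff\'e's lemma the latter convergence also holds in $L^1$. Moreover, $1-C_i^N(t)\leq1-C_i(2t)+2^{-N}t$. The $G_i^N$ are therefore tight by Kolmogorov's criterion, and they converge in law to $G_i$. Since $\nabla U$ is bounded and Lipschitz, Skorokhod's representation and Gr\"onwall's inequality for the integrable kernels $|\dot C_i|$ complete the proof.
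\end{proof}

A \emph{scale} is a number $\Lambda\in\{1,2,4,\dots\}$. Each estimate on the lift involves finitely many scales and is asserted for all $N$ large enough, depending on these scales and on $\eps$. Set
\[
\theta=\frac{1-\max(\alpha,\beta)}2,\qquad m_i(\Lambda)=\sum_{\lambda_k\leq\Lambda}\lambda_k\kappa_{ik},\qquad\kappa_i^\Lambda=\sum_{\Lambda<\lambda_k\leq2\Lambda}\kappa_{ik}=\kappa_i((\Lambda,2\Lambda]).
\]

\begin{lemma}\label{lem:spectral}
For all $i$ and all scales $\Lambda\leq\Lambda'$, we have $m_i(\Lambda)\lesssim(\Lambda/\Lambda')^{2\theta}\Lambda'\kappa_i^{\Lambda'}$. For $i\leq d$, we have $\kappa_i^\Lambda\asymp\kappa_i((\Lambda,\infty))\asymp\Lambda^{-\alpha}$.
\end{lemma}

\begin{proof}
By \eqref{eq:kappa}, $\kappa^{(\alpha)}(d\lambda)\asymp\min(\lambda^\alpha,\lambda^{-\alpha})\,d\lambda/\lambda$, which gives the second claim. For $i>d$, both $\int_0^\Lambda\lambda\,\kappa_i(d\lambda)$ and $\Lambda\kappa_i^\Lambda$ are comparable to $\Lambda\min((\eps\Lambda)^\beta,(\eps\Lambda)^{-\beta})$. The ratio of the values of this function at $\Lambda$ and $\Lambda'$ is at most $(\Lambda/\Lambda')^{1-\beta}$. The case $i\leq d$ is the same with $\alpha$ for $\beta$ and $\eps=1$. Finally, $m_i(\Lambda)\leq2\int_0^\Lambda\lambda\,\kappa_i(d\lambda)+2^{-N}$.
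\end{proof}

Let $\Pi_\Lambda$ be the conditional expectation under $\gamma$ given $(w_{ik}:\lambda_k\leq\Lambda)$, and let $\|\cdot\|$ be the norm of $L^2(\gamma)$. We identify a function $\omega$ on $\R^D$ with the function $\omega(z)$ of $w$. If $\omega_{\mathbf k,\mathbf l}$ are its Hermite coefficients in $(x,y)$, then Mehler's formula gives
\begin{equation}\label{eq:weaknorm}
\|\omega\|_{\Lambda,\eps}^2:=\|\Pi_\Lambda\omega\|^2=\sum_{\mathbf k,\mathbf l}r^{|\mathbf k|}r_\eps^{|\mathbf l|}\omega_{\mathbf k,\mathbf l}^2,\qquad r=\kappa^{(\alpha)}((0,\Lambda]),\quad r_\eps=\kappa^{(\beta)}((0,\eps\Lambda]).
\end{equation}
This does not depend on $N$.

\begin{lemma}\label{lem:weak}
Let $(\omega_j)$ be bounded in $L^2(\gamma)$ and suppose that $\int\omega_j(\cdot,y)\,\gamma(dy)\to0$ weakly. If $n=0$ or $\eps_j\to0$, then $\|\omega_j\|_{\Lambda,\eps_j}\to0$ for every scale $\Lambda$.
\end{lemma}

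\begin{proof}
The terms in \eqref{eq:weaknorm} with $\mathbf l\neq0$ contribute at most $r_{\eps_j}\|\omega_j\|^2\to0$. Each coefficient with $\mathbf l=0$ tends to $0$, and $r<1$.
\end{proof}

\subsection{A Priori Bounds}

\begin{lemma}\label{lem:apriori}
Let $U\in\U_M$ and let the initial law be in $\I_M$. Set $\Theta_t=\int_0^t\nabla_xU(X_r^\eps,Y_r^\eps)\,dr$. Then, for every $q\geq2$,
\[
\|\Theta_t-\Theta_s\|_{L^q}\lesssim|t-s|^{1-\frac\alpha2},\qquad s,t\in[0,T].
\]
Consequently, the laws of $\Theta$ in $\C^{\eta+1-\alpha}$ and of $X^\eps$ in $\C^\eta$ are tight, uniformly in $U$, $\eps$, and the initial law.
\end{lemma}

\begin{proof}
The initial law is at most $e^{3M}$ times the stationary one, so by Lemma~\ref{lem:lift} it suffices to treat the stationary lift. We may assume $0<t-s\leq1$. Fix $i\leq d$ and a scale $\Lambda\asymp(t-s)^{-1}$. With sums over $\Lambda<\lambda_k\leq2\Lambda$, put
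\[
u=\sum\sqrt{\kappa_{ik}}\,w_{ik},\qquad u'=\sum\lambda_k\sqrt{\kappa_{ik}}\,w_{ik},\qquad m=\sum\lambda_k\kappa_{ik}\asymp\Lambda^{1-\alpha}.
\]
Then $m\,\partial_iU\,dt=-du-u'\,dt+\sqrt{2m}\,dW$ for a Wiener process $W$. The stationary law is at most $e^{2M}\gamma$, so $\|u\|_{L^q}\lesssim\Lambda^{-\alpha/2}$ and $\|u'\|_{L^q}\lesssim\Lambda^{1-\alpha/2}$ at every time. Therefore
\[
\Lambda^{1-\alpha}\Big\|\int_s^t\partial_iU\,dr\Big\|_{L^q}\lesssim\Lambda^{-\frac\alpha2}+(t-s)\Lambda^{1-\frac\alpha2}+\big((t-s)\Lambda^{1-\alpha}\big)^{\frac12}\lesssim\Lambda^{-\frac\alpha2},
\]
which is the claimed bound. By Kolmogorov's criterion, $\Theta$ is bounded in probability in $\C^{\eta'+1-\alpha}$ for all $\eta'\in(\eta,\frac\alpha2)$. Since $X^\eps=X_0+\sigma_\alpha B-I^\alpha[\dot\Theta]-I^\alpha[X^\eps]$, the estimates \eqref{eq:gronwall} and \eqref{eq:hl} show that $X^\eps$ is bounded in probability in $\C^{\eta'}$.
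\end{proof}

\section{The Resolvent of the Lifted Dynamics}\label{sec:resolvent}

Write $\partial_{ik}=\partial/\partial w_{ik}$ and
\[
\langle\nabla u,\nabla v\rangle_\lambda=\sum_{i,k}\lambda_k\,\partial_{ik}u\,\partial_{ik}v,\qquad\cN=\sum_{i,k}\lambda_k\big(w_{ik}\partial_{ik}-\partial_{ik}^2\big).
\]
Let $H^1$ be the space with norm $\|v\|_1^2=\|v\|^2+\int|\nabla v|_\lambda^2\,d\gamma=\|(1+\cN)^{1/2}v\|^2$. Let $Q_\Lambda$ be the spectral projection of $\cN$ onto $[0,\Lambda]$. The operators $\cN$, $Q_\Lambda$, and $\Pi_\Lambda$ are all diagonal in the Hermite basis, and $\Pi_\Lambda Q_\Lambda=Q_\Lambda$. We call $v$ \emph{$\Lambda$-slow} if $\Pi_\Lambda v=v$ and \emph{$\Lambda$-high} if $Q_\Lambda v=0$. Thus $Q_\Lambda v$ is $\Lambda$-slow, $v-\Pi_\Lambda v$ is $\Lambda$-high, and
\begin{equation}\label{eq:high}
\|v\|\leq\Lambda^{-\frac12}\|v\|_1\qquad\text{if $v$ is $\Lambda$-high}.
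\end{equation}

Fix $s\geq1$. For a bounded function $\omega$, put
\[
\cE_\omega(u,v)=\int\big(suv+\langle\nabla u,\nabla v\rangle_\lambda\big)\,\omega\,d\gamma.
\]
Let $\cR_\rho g(w)$ be the expectation of $g$ under the lift started at $w$ and stopped at an independent exponential time of rate $s$. Then $v=\cR_\rho g$ is the unique element of $H^1$ with
\begin{equation}\label{eq:resolvent}
\cE_\rho(v,\phi)=s\int g\,\phi\,\rho\,d\gamma\qquad\forall\,\phi\in H^1.
\end{equation}
Since $e^{-M}\leq\rho\leq e^M$, we have $\|v\|_1\lesssim\|g\|$. Clearly also $|v|_\infty\leq|g|_\infty$.

\subsection{Almost Orthogonality}

The first lemma moves a derivative of the potential onto the modes in one dyadic band. With sums over $\Lambda<\lambda_k\leq2\Lambda$, define
\[
\mathcal D_i^\Lambda=\frac1{\kappa_i^\Lambda}\sum\sqrt{\kappa_{ik}}\,\partial_{ik},\qquad\zeta_i^\Lambda=\frac1{\kappa_i^\Lambda}\sum\sqrt{\kappa_{ik}}\,w_{ik}.
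\]

\begin{lemma}\label{lem:trade}
Let $\omega\in\C_b^1(\R^D)$, let $b\in L^2(\gamma)$ be $\Lambda$-slow, and let $v\in H^1$. Then
\begin{equation}\label{eq:trade}
\int b\,v\,\partial_i\omega\,d\gamma=\int b\,\omega\,\big(\zeta_i^\Lambda v-\mathcal D_i^\Lambda v\big)\,d\gamma.
\end{equation}
If $v$ is $\Lambda$-high, this is at most $2|\omega|_\infty(\Lambda\kappa_i^\Lambda)^{-\frac12}\|b\|\,\|v\|_1$ in absolute value.
\end{lemma}

\begin{proof}
We have $\mathcal D_i^\Lambda z_j=\delta_{ij}$, so $\partial_i\omega=\mathcal D_i^\Lambda\omega$. Since $b$ does not depend on the variables in the band, \eqref{eq:trade} is Gaussian integration by parts. By independence, $\|b\zeta_i^\Lambda\|=(\kappa_i^\Lambda)^{-1/2}\|b\|$. By Cauchy--Schwarz, $|\mathcal D_i^\Lambda v|\leq(\Lambda\kappa_i^\Lambda)^{-1/2}|\nabla v|_\lambda$. Now use \eqref{eq:high}.
\end{proof}

\begin{proposition}\label{prop:orthogonal}
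Let $\omega\in\C^1_b(\R^D)$ and let $\Lambda\leq\Lambda'$ be scales. If $u$ is $\Lambda$-slow and in the domain of $\cN$, and $v\in H^1$ is $\Lambda'$-high, then
\[
|\cE_\omega(u,v)|\lesssim|\omega|_\infty\Big(\frac\Lambda{\Lambda'}\Big)^{\theta}\big(\|u\|_1+\Lambda^{-\frac12}\|\cN u\|\big)\|v\|_1.
\]
\end{proposition}

\begin{proof}
Integration by parts gives
\[
\cE_\omega(u,v)=\int v\,(su+\cN u)\,\omega\,d\gamma-\sum_i\int b_i\,v\,\partial_i\omega\,d\gamma,\qquad b_i=\sum_{\lambda_k\leq\Lambda}\lambda_k\sqrt{\kappa_{ik}}\,\partial_{ik}u.
\]
The first integral obeys the claimed bound by \eqref{eq:high}, because $\theta\leq\frac12$. The function $b_i$ is $\Lambda'$-slow and $\|b_i\|^2\leq m_i(\Lambda)\|u\|_1^2$. Lemma~\ref{lem:trade} at scale $\Lambda'$ bounds the $i$th term of the sum by
\[
2|\omega|_\infty\Big(\frac{m_i(\Lambda)}{\Lambda'\kappa_i^{\Lambda'}}\Big)^{\frac12}\|u\|_1\|v\|_1.
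\]
We conclude with Lemma~\ref{lem:spectral}.
\end{proof}

This is where $\alpha<1$ is essential. For $\alpha=1$ the measure $\kappa^{(\alpha)}$ is a point mass, and there is no faster band to which the derivative could be moved.

\subsection{Gain of Regularity}

\begin{proposition}\label{prop:gain}
There is a $c=c(\alpha,\beta,D,M,s)\in(0,\theta]$ such that, for all $U\in\U_M$, $g\in L^2(\gamma)$, and all scales $\Lambda$,
\[
\big\|(1-Q_\Lambda)\cR_\rho g\big\|_1\lesssim\Lambda^{-c}\|g\|.
\]
\end{proposition}

\begin{proof}
Let $\|g\|=1$, $v=\cR_\rho g$, and $\Lambda=2^J$. Decompose $v=\sum_{l\geq0}v_l$ with $v_0=Q_1v$ and $v_l=(Q_{2^l}-Q_{2^{l-1}})v$. This sum is orthogonal in $H^1$. Put
\[
e_l=\|v_l\|_1,\qquad\tilde v_j=\sum_{l>j}v_l,\qquad t_j^2=\|\tilde v_j\|_1^2=\sum_{l>j}e_l^2.
\]
Each $v_l$ is $2^l$-slow and $\|\cN v_l\|\leq2^{l/2}e_l$. For $j\leq J$, we test \eqref{eq:resolvent} with $\tilde v_j$ and apply \eqref{eq:high} and Proposition~\ref{prop:orthogonal}:
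\[
e^{-M}t_j^2\leq\cE_\rho(\tilde v_j,\tilde v_j)=s\int g\,\tilde v_j\,\rho\,d\gamma-\sum_{l\leq j}\cE_\rho(v_l,\tilde v_j)\lesssim\Big(2^{-\frac j2}+\sum_{l\leq j}2^{-\theta(j-l)}e_l\Big)t_j.
\]
By Cauchy--Schwarz, $t_j^2\lesssim2^{-j}+\sum_{l\leq j}2^{-\theta(j-l)}e_l^2$.

Let $\delta\in(0,\frac\theta2]$ and $S=\sum_{l=0}^J2^{\delta l}e_l^2$. Multiplying the last bound by $2^{\delta j}$ and summing, we find
\begin{equation}\label{eq:hole}
\sum_{j=0}^J2^{\delta j}t_j^2\leq C_0(1+S),
\end{equation}
where $C_0$ depends neither on $\delta$ nor on $J$. On the other hand, since $2^\delta-1\leq\delta$,
\[
\sum_{j=0}^J2^{\delta j}t_j^2\geq\sum_{l=0}^Je_l^2\,\frac{2^{\delta l}-1}{2^\delta-1}\geq\frac{S-\|v\|_1^2}{\delta}.
\]
Choosing $\delta\leq(2C_0)^{-1}$, we obtain $S\leq1+2\|v\|_1^2\lesssim1$. Then \eqref{eq:hole} gives $t_J^2\lesssim2^{-\delta J}$, which is the claim with $c=\frac\delta2$.
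\end{proof}

\subsection{Stability under Weak Perturbations}

\begin{proposition}\label{prop:stability}
Let $U,U'\in\U_M$, $\rho'=e^{-U'}$, and $\omega=\rho-\rho'$. If $|g|_\infty\leq1$, then, for all scales $\Lambda\leq\Lambda'$,
\[
\|\cR_\rho g-\cR_{\rho'}g\|_1\lesssim\Lambda^{-\frac c2}+\|g-\Pi_\Lambda g\|+\Big(\frac\Lambda{\Lambda'}\Big)^\theta+\Lambda^{\frac12}\|\omega\|_{\Lambda',\eps}.
\]
\end{proposition}

\begin{proof}
Let $v=\cR_\rho g$ and $\phi=\cR_{\rho'}g-v$. Subtracting the two equations \eqref{eq:resolvent} gives
\begin{equation}\label{eq:difference}
e^{-M}\|\phi\|_1^2\leq\cE_{\rho'}(\phi,\phi)=\cE_\omega(v,\phi)-s\int g\,\phi\,\omega\,d\gamma.
\end{equation}
We approximate $v$ by the $\Lambda$-slow function $u=\Pi_\Lambda e^{-\cN/\Lambda}v$. It has three properties.

First, $\|v-u\|_1\lesssim\Lambda^{-c/2}$. Indeed, take a scale $\Lambda_0\leq\Lambda$ with $\Lambda_0\asymp\Lambda^{1/2}$. The diagonal operator $1-\Pi_\Lambda e^{-\cN/\Lambda}$ is a contraction on $H^1$, and its norm on the range of $Q_{\Lambda_0}$ is at most $\Lambda_0/\Lambda$. Proposition~\ref{prop:gain} controls the remaining part of $v$.

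Second, $\|u\|_1+\Lambda^{-1/2}\|\cN u\|\lesssim\|v\|_1\lesssim1$ by spectral calculus.

Third, $|u|\leq1$ and $|\nabla u|_\lambda^2\leq\frac\Lambda2$ pointwise. To see this, note that Mehler's formula expresses $\partial_{ik}e^{-t\cN}v(w)$ as $(e^{2\lambda_kt}-1)^{-1/2}\,\E[\mathsf v\,\mathsf n_{ik}]$, where the $\mathsf n_{ik}$ are independent standard Gaussians and $|\mathsf v|\leq1$. Bessel's inequality gives $|\nabla e^{-t\cN}v|_\lambda^2\leq(2t)^{-1}$, and applying $\Pi_\Lambda$ preserves this bound.

Now split $\phi=\phi'+\phi''$ with $\phi'=Q_{\Lambda'}\phi$. The first two properties and Proposition~\ref{prop:orthogonal} give
\[
|\cE_\omega(v-u,\phi)|+|\cE_\omega(u,\phi'')|\lesssim\big(\Lambda^{-\frac c2}+(\Lambda/\Lambda')^\theta\big)\|\phi\|_1.
\]
Both $u$ and $\phi'$ are $\Lambda'$-slow, so the third property gives
\[
|\cE_\omega(u,\phi')|=|\cE_{\Pi_{\Lambda'}\omega}(u,\phi')|\lesssim\Lambda^{\frac12}\|\omega\|_{\Lambda',\eps}\|\phi\|_1.
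\]
In the same way, writing $g\phi=(g-\Pi_\Lambda g)\phi+(\Pi_\Lambda g)\phi''+(\Pi_\Lambda g)\phi'$, we find
\[
\Big|\int g\,\phi\,\omega\,d\gamma\Big|\lesssim\big(\|g-\Pi_\Lambda g\|+(\Lambda')^{-\frac12}+\|\omega\|_{\Lambda',\eps}\big)\|\phi\|_1.
\]
Inserting these bounds into \eqref{eq:difference} finishes the proof.
\end{proof}

We now return to the fractional equation. Fix Lipschitz functions $f_0,\dots,f_L:\R^d\to[-1,1]$ and rates $s_1,\dots,s_L\geq1$. Let $0=\tau_0<\tau_1<\dots<\tau_L$ have independent exponential increments with these rates, independent of everything else. For the solution of \eqref{eq:slow}--\eqref{eq:fast} with initial law $a\gamma$, define
\[
\Psi_\eps(U,a)=\E\prod_{l=0}^Lf_l(X^\eps_{\tau_l}).
\]
By uniqueness of Laplace transforms, these numbers determine the law of a continuous process.

\begin{corollary}\label{cor:laws}
There is a $c'>0$ such that, for $U,U'\in\U_M$, $a\gamma,a'\gamma\in\I_M$, and all scales $\Lambda\leq\Lambda'$,
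\[
|\Psi_\eps(U,a)-\Psi_\eps(U',a')|\lesssim\Lambda^{-c'}+\Big(\frac\Lambda{\Lambda'}\Big)^\theta+\Lambda^{\frac12}\|\rho-\rho'\|_{\Lambda',\eps}+\|a-a'\|_{\Lambda,\eps}.
\]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:lift} and dominated convergence, it suffices to consider the lift. Set $v_{L+1}=1$ and define, by descending induction, $g_l=f_l(x)v_{l+1}$ and $v_l=\cR_\rho g_l$, where the resolvent has rate $s_l$. Define $g'_l$ and $v_l'$ in the same way from $\rho'$. By the Markov property, the quantity to be bounded is $|\int ag_0\,d\gamma-\int a'g_0'\,d\gamma|$.

We have $|g_l|\leq1$ and $\|v_{l+1}\|_1\lesssim1$. The function $f_l(\Pi_\Lambda x)\,\Pi_\Lambda v_{l+1}$ is $\Lambda$-slow. Hence, by Lemma~\ref{lem:spectral} and \eqref{eq:high},
\[
\|g_l-\Pi_\Lambda g_l\|\lesssim\|x-\Pi_\Lambda x\|+\|v_{l+1}-\Pi_\Lambda v_{l+1}\|\lesssim\Lambda^{-\frac\alpha2}.
\]
Since $\|v_l-v_l'\|\lesssim\|\cR_\rho g_l-\cR_{\rho'}g_l\|+\|v_{l+1}-v'_{l+1}\|$, Proposition~\ref{prop:stability} and induction bound $\|g_0-g_0'\|$ by the first three terms in the claim. Finally,
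\[
\Big|\int(a-a')g_0\,d\gamma\Big|\lesssim\|g_0-\Pi_\Lambda g_0\|+\|a-a'\|_{\Lambda,\eps}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:continuity}}

Take $n=0$. Let $(\pi_j,\nu_j)\to(\pi,\nu)$ in $\G_M\times\I_M$ with $\pi_j$ smooth, and write $\pi_j=e^{-U_j}\gamma$ and $\nu_j=a_j\gamma$. These densities are uniformly bounded, so they converge weakly in $L^2(\gamma)$. Corollary~\ref{cor:laws} and Lemma~\ref{lem:weak} give
\[
\limsup_{j,j'\to\infty}|\Psi(U_j,a_j)-\Psi(U_{j'},a_{j'})|\lesssim\Lambda^{-c'}+(\Lambda/\Lambda')^\theta.
\]
Letting $\Lambda'\to\infty$ and then $\Lambda\to\infty$ shows that $\Psi(U_j,a_j)$ converges. By Lemma~\ref{lem:apriori} the laws of the solutions are tight in $\C^\eta$ on every bounded time interval, so they converge. Interlacing two sequences shows that the limit depends only on $(\pi,\nu)$. We call it $\prob_{\pi,\nu}$.

The smooth measures are dense in $\G_M$, as one sees by applying the Ornstein--Uhlenbeck semigroup to $d\pi/d\gamma$. Thus $\prob_{\pi,\nu}$ is defined on all of $\G_M\times\I_M$. A diagonal argument shows that it is continuous, and it is unique by density. Stationarity and reversibility of $\prob_{\pi,\pi}$ hold for smooth $\pi$ by Lemma~\ref{lem:lift} and pass to the limit. The last assertion follows since $\G_M$ is closed and $\pi$ is a marginal of $\prob_{\pi,\pi}$.\qed

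\section{The Averaging Principle}\label{sec:averaging}

\subsection{The Force along the Slow Motion}

The next estimate compares the microscopic force with the effective one after integration in time.

\begin{proposition}\label{prop:force}
Let $U\in\U_M$, let $\bar U\in\C_b^2(\R^d)$ with $|\bar U|\leq M$, and set $\omega=e^{-U}-e^{-\bar U}$. Let the initial law be in $\I_M$. Then, for $i\leq d$, $t\leq T$, and every scale $\Lambda$,
\[
\Big\|\int_0^t\big(\partial_iU(X_r^\eps,Y_r^\eps)-\partial_i\bar U(X_r^\eps)\big)\,dr\Big\|_{L^2}\lesssim\Lambda^{-\frac{1-\alpha}2}+\Lambda^{\frac\alpha2}\|\omega\|_{2\Lambda,\eps}+\|\omega\,\partial_i\bar U\|_{\Lambda,\eps}.
\]
The constant may depend on $|\nabla\bar U|_\infty$.
\end{proposition}

\begin{proof}
As before, it suffices to treat the stationary lift. Let $\Delta$ denote the right-hand side and put $g=\partial_iU-\partial_i\bar U$. A direct computation gives
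\[
g\rho=-\partial_i\omega-\omega\,\partial_i\bar U.
\]
Let $v\in H^1$ and split $v=v'+v''$ with $v'=Q_\Lambda v$. Lemma~\ref{lem:trade} with $b=1$, together with \eqref{eq:high} and Lemma~\ref{lem:spectral}, gives
\[
\Big|\int v''g\rho\,d\gamma\Big|\lesssim\big(\Lambda^{-\frac{1-\alpha}2}+\Lambda^{-\frac12}\big)\|v\|_1.
\]
By \eqref{eq:trade} with $b=v'$ and the constant function $1$, we have $\int v'\partial_i\omega\,d\gamma=\int v'\zeta_i^\Lambda\omega\,d\gamma$. The function $v'\zeta_i^\Lambda$ is $2\Lambda$-slow and has norm $\lesssim\Lambda^{\alpha/2}\|v\|$. Therefore
\[
\Big|\int v'g\rho\,d\gamma\Big|\lesssim\big(\Lambda^{\frac\alpha2}\|\omega\|_{2\Lambda,\eps}+\|\omega\,\partial_i\bar U\|_{\Lambda,\eps}\big)\|v\|.
\]
Altogether, $|\int vg\rho\,d\gamma|\lesssim\Delta\|v\|_1$ for all $v\in H^1$.

Let $\mu_g$ be the spectral measure of $g$ for the negative generator of the lift. By duality, the last bound says that $\int(1+\lambda)^{-1}\mu_g(d\lambda)\lesssim\Delta^2$. By reversibility,
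\[
\E\Big(\int_0^tg(z_r)\,dr\Big)^2=\int\!\int_0^t\!\int_0^te^{-\lambda|r-r'|}\,dr\,dr'\,\mu_g(d\lambda)\leq\int\min\Big(t^2,\frac{2t}\lambda\Big)\mu_g(d\lambda)\lesssim\Delta^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:averaging}}\label{sec:proof_averaging}

We begin with the second assertion. Write $e^{-V^\eps}dz=e^{-U^\eps}\gamma$. Then $U^\eps$ is bounded by $M$ and has bounded Hessian, so $U^\eps\in\U_M$. Define $\bar U^\eps(x)=-\log\int e^{-U^\eps(x,y)}\gamma(dy)$, which also belongs to $\U_M$. With $\bar U^\eps$ in place of $U^\eps$, the slow equation decouples from the fast one, and its solution has law $\prob_{\pi^\eps,\nu}$, where $\pi^\eps=e^{-\bar U^\eps}\gamma$. Since $\pi^\eps\to\pi$, these laws converge to $\prob_{\pi,\nu}$ by Theorem~\ref{thm:continuity}.

The difference $e^{-U^\eps}-e^{-\bar U^\eps}$ has zero average in $y$. If $a\gamma$ is the initial law, Corollary~\ref{cor:laws} and Lemma~\ref{lem:weak} therefore show that $\Psi_\eps(U^\eps,a)-\Psi_\eps(\bar U^\eps,a)\to0$. The claim follows by tightness.

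We turn to the first assertion. By conditioning on the event that the initial density with respect to $\gamma$, evaluated at $(X_0,Y_0)$, is at most a large constant, we may assume that this density is bounded.

Next we localize. Let $\chi:\R^d\to[0,1]$ be smooth, compactly supported, and equal to $1$ on $\{|x|\leq R\}$. Define $U^\eps$ and $\bar U$ by
\[
e^{-U^\eps}=\chi(x)\,e^{\frac12|z|^2-V^\eps}+1-\chi(x),\qquad e^{-\bar U}=(2\pi)^{-\frac n2}\chi(x)\,e^{\frac12|x|^2-F}+1-\chi(x).
\]
By \eqref{eq:bounded} and the bounds on the Hessians, there is an $M$ such that $U^\eps,\bar U\in\U_M$ for all $\eps$ and the initial law is in $\I_M$. Moreover, the $y$-average of $\omega^\eps=e^{-U^\eps}-e^{-\bar U}$ tends to $0$ weakly in $L^2(\gamma)$, and so does that of $\omega^\eps\partial_i\bar U$.

Let $(\tilde X^\eps,\tilde Y^\eps)$ solve \eqref{eq:slow}--\eqref{eq:fast} with potential $\frac12|z|^2+U^\eps$. Let $\tilde X$ solve \eqref{eq:fle} with potential $\tilde F=\frac12|x|^2+\bar U$. Then
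\[
\tilde X^\eps=X_0+\sigma_\alpha B-I^\alpha[\dot\Theta^\eps]-I^\alpha[\nabla\tilde F(\tilde X^\eps)],\qquad\Theta^\eps_t=\int_0^t\big(\nabla_xU^\eps(\tilde X_r^\eps,\tilde Y_r^\eps)-\nabla\bar U(\tilde X_r^\eps)\big)\,dr.
\]
We apply Proposition~\ref{prop:force} and Lemma~\ref{lem:weak}, letting first $\eps\to0$ and then $\Lambda\to\infty$. This shows that $\Theta^\eps_t\to0$ in $L^2$ for each $t$. By Lemma~\ref{lem:apriori} and the boundedness of $\nabla\bar U$, the family $(\Theta^\eps)$ is tight in $\C^{\eta+1-\alpha}$. It therefore converges to $0$ in this space in probability. Now \eqref{eq:gronwall} and \eqref{eq:hl} give $\tilde X^\eps\to\tilde X$ in $\C^\eta$ in probability.

On $\{|x|<R\}$ the modified drifts coincide with the original ones. By uniqueness for Volterra equations, we thus have $\tilde X=\bar X$ and $\tilde X^\eps=X^\eps$ on $[0,T]$ on the event $\{|\bar X|_\infty<R-1,\ |\tilde X^\eps-\tilde X|_\infty<1\}$. Since $\bar X$ is a global solution, letting $R\to\infty$ concludes the proof.\qed

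\subsection{Random Media}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
The process $\hat X_t^\eps=\eps X^\eps_{\eps^{-2/\alpha}t}$ solves \eqref{eq:fle} with potential $V^\eps(x)=V(x/\eps)-f\cdot x$ and with the fBm $B^\eps_t=\eps B_{\eps^{-2/\alpha}t}$. By stationarity of $V$, the joint law of $(\hat X^\eps-\hat X^\eps_0,B^\eps)$ does not change if we start $\hat X^\eps$ from an independent point that is uniform on $[0,1]^d$. By the ergodic theorem, almost every realization of $V$ satisfies
\[
e^{-V^\eps}\to\E\big[e^{-V(0)}\big]\,e^{f\cdot x}
\]
in the sense of distributions. Theorem~\ref{thm:averaging} thus applies to almost every realization, with $n=0$ and $\nabla F=-f$. It remains to note that $I^\alpha[f](t)=t^\alpha f/\Gamma(1+\alpha)$.
\end{proof}

\section{The Generalized Langevin Equation with Inertia}\label{sec:inertial}

With inertia the lift is no longer reversible, and the noise does not act on the position directly. We replace the spectral arguments by explicit test functions in the spirit of hypocoercivity \cite{Vil09}. In this section constants may depend on $V$ and $K$. We normalize $\int_{[0,1)^d}e^{-V}dx=1$. Since the initial density is bounded, it suffices to prove all moment bounds for the Gibbs initial condition.

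\subsection{The Lift and its Time Reversal}

With $\Xi_t=\int_0^t\xi_s\,ds$, the integrated form of \eqref{eq:gle} is
\begin{equation}\label{eq:gle_int}
\int_0^tK(t-s)(X_s-X_0)\,ds=\Xi_t-\int_0^t\nabla V(X_s)\,ds-(P_t-P_0).
\end{equation}
Discretize $\mathfrak m$ on the grid of Section~\ref{sec:lift}, with weights $c_k$, and consider the $\R^d$-valued processes
\[
dx=p\,dt,\qquad dp=(\zeta-\nabla V(x))\,dt,\qquad dw_k=-(\lambda_kw_k+\sqrt{c_k}\,p)\,dt+\sqrt{2\lambda_k}\,dW_k.
\]
Here $\zeta=\sum_k\sqrt{c_k}\,w_k$, and the $w_k(0)$ are independent standard Gaussians, independent of $(x_0,p_0)$. Solving for $w_k$ shows that $(x,p)$ satisfies \eqref{eq:gle} with the kernel $K^N(t)=\sum_kc_ke^{-\lambda_kt}$. We have $K^N\to K$ locally uniformly and $K^N(0)=K(0)$, so the integrated noises converge in law. By Gr\"onwall's inequality, $(x,p)\to(X,P)$ in law. Moment bounds that are uniform in $N$ therefore pass to $(X,P)$ by Fatou's lemma.

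Modulo $\mathbb Z^d$ in $x$, the lift is stationary with law $e^{-V}dx\otimes\gamma(dp)\otimes\gamma(dw)$. All norms below refer to this law. The generator is $\sA+\sS$, where
\[
\sA=p\cdot\mathcal D+(\zeta-\nabla V)\cdot\nabla_p,\qquad\mathcal D=\nabla_x-\sum_k\sqrt{c_k}\,\nabla_{w_k},\qquad\sS=\sum_k\lambda_k(\Delta_{w_k}-w_k\cdot\nabla_{w_k}).
\]
The operator $\sA$ is antisymmetric and $\sS$ is symmetric. The time-reversed process is the diffusion with generator $-\sA+\sS$. Put $|\nabla u|_\lambda^2=\sum_k\lambda_k|\nabla_{w_k}u|^2$ and $\|g\|_{-1}=\sup\{\E[gv]:\E|\nabla v|_\lambda^2\leq1\}$. We call a function \emph{admissible} if it is a polynomial in $(p,w)$ with smooth periodic coefficients in $x$.

\begin{lemma}\label{lem:lz}
For admissible $u$ and $g$, and for $q\geq2$,
\[
\Big\|\int_0^t\sA u\,dr\Big\|_{L^q}\lesssim\|u\|_{L^q}+\sqrt t\,\big\||\nabla u|_\lambda\big\|_{L^q},\qquad\Big\|\int_0^tg\,dr\Big\|_{L^2}\lesssim\sqrt t\,\|g\|_{-1}.
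\]
\end{lemma}

\begin{proof}
This is the decomposition of \cite{LZ88}. Let $u_r$ be the value of $u$ along the process. It\^o's formula for the process and for its reversal on $[0,t]$ gives
\[
u_t-u_0=\int_0^t(\sA+\sS)u\,dr+\mathcal M,\qquad u_0-u_t=\int_0^t(-\sA+\sS)u\,dr+\hat{\mathcal M}.
\]
By the Burkholder--Davis--Gundy inequality and stationarity, the martingale increments $\mathcal M$ and $\hat{\mathcal M}$ have $L^q$ norm $\lesssim\sqrt t\,\||\nabla u|_\lambda\|_{L^q}$. Subtracting the identities proves the first bound. If $\|g\|_{-1}<\infty$, then $g$ has zero mean in $w$. Hence $g=\sS u$ for an admissible $u$ with $\||\nabla u|_\lambda\|_{L^2}=\|g\|_{-1}$, and adding the identities proves the second bound.
\end{proof}

\subsection{Bounds on the Displacement and on the Force}

From now on $\Lambda$ is a \emph{negative} power of $2$. By Karamata's Tauberian theorem \cite[\S1.7]{BGT87}, $\mathfrak m((0,\Lambda])$ is asymptotic to a positive multiple of $\Lambda^\alpha$ as $\Lambda\to0$. Summing over dyadic bands, we find a $\Lambda_0$ such that, for $\Lambda\leq\Lambda_0$ and $N$ large,
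\begin{equation}\label{eq:karamata}
c_\Lambda:=\sum_{\lambda_k\leq\Lambda}c_k\asymp\Lambda^\alpha,\qquad\mathfrak f_\Lambda:=\sum_{\lambda_k>\Lambda}\frac{c_k}{\lambda_k}\asymp\Lambda^{\alpha-1},\qquad\sum_{\lambda_k>\Lambda}\frac{c_k}{\lambda_k^2}\lesssim\Lambda^{\alpha-2}.
\end{equation}
We may also assume that the band $J=\{k:\Lambda_0<\lambda_k\leq2\Lambda_0\}$ has positive mass $c_J=\sum_{k\in J}c_k$.

\begin{proposition}\label{prop:inertial}
For all $q\geq2$ and $t\geq0$,
\[
\|X_t-X_0\|_{L^q}\lesssim t^{\frac\alpha2},\qquad\Big\|\int_0^t\nabla V(X_r)\,dr\Big\|_{L^2}\lesssim t^{\frac1{1+\alpha}}.
\]
\end{proposition}

\begin{proof}
For bounded $t$ both left-hand sides are $\lesssim t$. We therefore take $t$ large and work with the lift.

For the first bound, let $u=\sum_{\lambda_k>\Lambda}\sqrt{c_k}\,w_k/\lambda_k$. Then $\sA u=-\mathfrak f_\Lambda p$, and each coordinate of $u$ has $|\nabla u|_\lambda^2=\mathfrak f_\Lambda$. Lemma~\ref{lem:lz} and \eqref{eq:karamata} give
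\[
\Lambda^{\alpha-1}\|x_t-x_0\|_{L^q}\lesssim\Lambda^{\frac\alpha2-1}+t^{\frac12}\Lambda^{\frac{\alpha-1}2},
\]
and we choose $\Lambda\asymp t^{-1}$.

For the second bound, write $e^{-V}-1=\operatorname{div}h$ with $h$ smooth and periodic. Split $\zeta=\zeta^{\mathrm s}+\zeta^{\mathrm f}$, where $\zeta^{\mathrm s}=\sum_{\lambda_k\leq\Lambda}\sqrt{c_k}\,w_k$, and put $\zeta^J=\sum_{k\in J}\sqrt{c_k}\,w_k$. Then $\mathcal D_j\zeta_l^{\mathrm s}=-c_\Lambda\delta_{jl}$ and $\mathcal D_j\zeta^J_l=-c_J\delta_{jl}$. Fix a coordinate $i$ and define
\[
\Phi=e^V\big((e^{-V}-1)e_i-\zeta_i^{\mathrm s}h\big),\qquad\Phi_{jl}=\mathcal D_j\Phi_l.
\]
These are functions of $(x,\zeta^{\mathrm s})$ only. A direct computation shows that
\begin{equation}\label{eq:flux}
\mathcal D\cdot\Phi+(\zeta^{\mathrm s}-\nabla V)\cdot\Phi=-\partial_iV+\mathfrak r,\qquad\mathfrak r=e^V\big(c_\Lambda h_i-(h\cdot\zeta^{\mathrm s})\zeta_i^{\mathrm s}\big),
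\end{equation}
and $\|\mathfrak r\|_{L^2}\lesssim c_\Lambda$.

Summing over repeated indices, we take the test function
\[
u=p\cdot\Phi+c_J^{-1}\Phi_{jl}\,\zeta_j^Jp_l.
\]
In $\sA u$, the term $p_jp_l\Phi_{jl}$ from the first summand is cancelled by the derivative of $\zeta^J$ in the second. Using \eqref{eq:flux}, we are left with
\begin{gather*}
\sA u=-\partial_iV+\mathfrak r+\zeta^{\mathrm f}\cdot\Phi+g,\\
g=c_J^{-1}\zeta_j^J\big(p_mp_l\,\mathcal D_m\Phi_{jl}+(\zeta-\nabla V)_l\,\Phi_{jl}\big)-\Phi_{jj}.
\end{gather*}
Since $\sum_kc_k=K(0)<\infty$, the $L^2$ norms of $u$, $|\nabla u|_\lambda$, $\Phi$, and $g$ are bounded uniformly in $N$ and $\Lambda$. The function $g$ has zero mean with respect to $(w_k)_{k\in J}$, because the mean of $\zeta_j^J\zeta_l$ over these variables is $c_J\delta_{jl}$. The Gaussian Poincar\'e inequality thus gives $\|g\|_{-1}\lesssim\Lambda_0^{-1/2}\lesssim1$. Furthermore,
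\[
\E\big[(\zeta^{\mathrm f}\cdot\Phi)\,v\big]=\sum_{\lambda_k>\Lambda}\sqrt{c_k}\,\E\big[\Phi\cdot\nabla_{w_k}v\big],
\]
so that $\|\zeta^{\mathrm f}\cdot\Phi\|_{-1}\lesssim\mathfrak f_\Lambda^{1/2}$ by Cauchy--Schwarz. Lemma~\ref{lem:lz} and \eqref{eq:karamata} now yield
\[
\Big\|\int_0^t\partial_iV(x_r)\,dr\Big\|_{L^2}\lesssim t\Lambda^\alpha+t^{\frac12}\Lambda^{\frac{\alpha-1}2}.
\]
The choice $\Lambda\asymp t^{-1/(1+\alpha)}$ gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inertial}}

Set $X^\tau_t=\tau^{-\alpha/2}(X_{\tau t}-X_0)$ and $K_\tau(t)=\tau^\alpha K(\tau t)$. For the Gibbs initial condition $X$ has stationary increments. Proposition~\ref{prop:inertial} therefore gives $\|X_t^\tau-X_s^\tau\|_{L^q}\lesssim|t-s|^{\alpha/2}$ for all $q$, so $(X^\tau)$ is tight in $\C^\eta$. Rescaling \eqref{eq:gle_int}, we get
\[
\int_0^tK_\tau(t-s)X_s^\tau\,ds=\tau^{\frac\alpha2-1}\,\Xi_{\tau t}-\tau^{\frac\alpha2-1}\Big(\int_0^{\tau t}\nabla V(X_r)\,dr+P_{\tau t}-P_0\Big).
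\]
Since $\frac1{1+\alpha}<1-\frac\alpha2$ for $\alpha\in(0,1)$, the last term tends to $0$ in $L^2$ by Proposition~\ref{prop:inertial}.

We have $K_\tau\to k_\alpha$ pointwise and $K_\tau\lesssim k_\alpha$, so the convergence holds in $L^1([0,T])$. Consequently, the Gaussian processes $\tau^{\alpha/2-1}\Xi_{\tau\cdot}$ converge to $\int_0^\cdot\xi_s^\alpha\,ds$ in the sense of finite-dimensional distributions. By \eqref{eq:noise}, every limit point $X^\infty$ of $(X^\tau)$ satisfies
\[
I^{1-\alpha}[X^\infty]\overset d=I^{1-\alpha}[\sigma_\alpha B].
\]
The map $I^{1-\alpha}$ is continuous and injective on $\C([0,T],\R^d)$, so $X^\infty\overset d=\sigma_\alpha B$. The asymptotics of the mean-square displacement follow because $X_1^\tau$ is bounded in $L^4$.\qed

\begin{thebibliography}{GHMN20}
\footnotesize

\bibitem[BG26]{BG26} A.~Blessing Neam\c tu and M.~Ghani Varzaneh. Synchronization by noise for stochastic differential equations driven by fractional Brownian motion. arXiv:2603.12774, 2026.

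\bibitem[BGT87]{BGT87} N.~H. Bingham, C.~M. Goldie, and J.~L. Teugels. \emph{Regular Variation}. Cambridge University Press, 1987.

\bibitem[BZ14]{BZ14} S.~K. Bounebache and L.~Zambotti. A skew stochastic heat equation. \emph{J. Theoret. Probab.} 27, 2014.

\bibitem[CC98]{CC98} P.~Carmona and L.~Coutin. Fractional Brownian motion and the Markov property. \emph{Electron. Commun. Probab.} 3, 1998.

\bibitem[CG16]{CG16} R.~Catellier and M.~Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.} 126, 2016.

\bibitem[CL92]{CL92} Y.-C. Chen and J.~L. Lebowitz. Quantum particle in a washboard potential. I, II. \emph{Phys. Rev. B} 46, 1992.

\bibitem[DDP23]{DDP23} A.~B. Duncan, M.~H. Duong, and G.~A. Pavliotis. Brownian motion in an $N$-scale periodic potential. \emph{J. Stat. Phys.} 190, 2023.

\bibitem[DHL26]{DHL26} K.~Dareiotis, E.~M. Haress, and K.~L\^e. Regularising flows and singular fractional SDEs with superlinear dissipation. arXiv:2610.23113, 2026.

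\bibitem[GG25]{GG25} L.~Galeati and M.~Gerencs\'er. Solution theory of fractional SDEs in complete subcritical regimes. \emph{Forum Math. Sigma} 13, 2025.

\bibitem[GH11]{GH11} I.~Goychuk and P.~H\"anggi. Subdiffusive dynamics in washboard potentials: two different approaches and different universality classes. In \emph{Fractional Dynamics: Recent Advances}. World Scientific, 2011.

\bibitem[GHMN20]{GHMN20} N.~E. Glatt-Holtz, D.~P. Herzog, S.~A. McKinley, and H.~D. Nguyen. The generalized Langevin equation with power-law memory in a nonlinear potential well. \emph{Nonlinearity} 33, 2020.

\bibitem[GKMR14]{GKMR14} R.~Gorenflo, A.~A. Kilbas, F.~Mainardi, and S.~V. Rogosin. \emph{Mittag-Leffler Functions, Related Topics and Applications}. Springer, 2014.

\bibitem[Goy09]{Goy09} I.~Goychuk. Viscoelastic subdiffusion: from anomalous to normal. \emph{Phys. Rev. E} 80, 2009.

\bibitem[Hai05]{Hai05} M.~Hairer. Ergodicity of stochastic differential equations driven by fractional Brownian motion. \emph{Ann. Probab.} 33, 2005.

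\bibitem[HL20]{HL20} M.~Hairer and X.-M. Li. Averaging dynamics driven by fractional Brownian motion. \emph{Ann. Probab.} 48, 2020.

\bibitem[Kub66]{Kub66} R.~Kubo. The fluctuation-dissipation theorem. \emph{Rep. Prog. Phys.} 29, 1966.

\bibitem[Kup04]{Kup04} R.~Kupferman. Fractional kinetics in Kac--Zwanzig heat bath models. \emph{J. Stat. Phys.} 114, 2004.

\bibitem[KV86]{KV86} C.~Kipnis and S.~R.~S. Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} 104, 1986.

\bibitem[KX04]{KX04} S.~C. Kou and X.~S. Xie. Generalized Langevin equation with fractional Gaussian noise: subdiffusion within a single protein molecule. \emph{Phys. Rev. Lett.} 93, 2004.

\bibitem[LJ62]{LJ62} S.~Lifson and J.~L. Jackson. On the self-diffusion of ions in a polyelectrolyte solution. \emph{J. Chem. Phys.} 36, 1962.

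\bibitem[LLL17]{LLL17} L.~Li, J.-G. Liu, and J.~Lu. Fractional stochastic differential equations satisfying fluctuation-dissipation theorem. \emph{J. Stat. Phys.} 169, 2017.

\bibitem[LPS23]{LPS23} X.-M. Li, F.~Panloup, and J.~Sieber. On the (non)stationary density of fractional-driven stochastic differential equations. \emph{Ann. Probab.} 51, 2023.

\bibitem[LS22]{LS22} X.-M. Li and J.~Sieber. Slow-fast systems with fractional environment and dynamics. \emph{Ann. Appl. Probab.} 32, 2022.

\bibitem[LZ88]{LZ88} T.~J. Lyons and W.~A. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.

\bibitem[MN18]{MN18} S.~A. McKinley and H.~D. Nguyen. Anomalous diffusion and the generalized Langevin equation. \emph{SIAM J. Math. Anal.} 50, 2018.

\bibitem[OP11]{OP11} M.~Ottobre and G.~A. Pavliotis. Asymptotic analysis for the generalized Langevin equation. \emph{Nonlinearity} 24, 2011.

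\bibitem[PSV21]{PSV21} G.~A. Pavliotis, G.~Stoltz, and U.~Vaes. Scaling limits for the generalized Langevin equation. \emph{J. Nonlinear Sci.} 31, 2021.

\bibitem[SKM93]{SKM93} S.~G. Samko, A.~A. Kilbas, and O.~I. Marichev. \emph{Fractional Integrals and Derivatives}. Gordon and Breach, 1993.

\bibitem[Vil09]{Vil09} C.~Villani. Hypocoercivity. \emph{Mem. Amer. Math. Soc.} 202, 2009.

\bibitem[Wid71]{Wid71} K.-O. Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} 5, 1971.

\bibitem[YX26]{YX26} X.~Yang and Y.~Xu. Central limit theorem for slow-fast system under mixed fractional Brownian motion. arXiv:2604.25336, 2026.

\end{thebibliography}

\end{document}
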